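# An optimal interior Hessian estimate and the singular set for Hessian and Hessian quotient equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study admissible viscosity solutions of $\sigma_k(D^2u)/\sigma_l(D^2u)=f(x)$ for all $0\le l<k\le n$, without convexity assumptions. Pointwise Hessian estimates fail when $k-l\ge3$. We prove that an interior estimate for $D^2u$ in $L\log^2L$ always holds. The exponent $2$ is optimal for the $k$-Hessian equation with $k\ge3$, and is new even for the Monge–Ampère equation. We also extend Pogorelov's regularity theorem to all quotients, bound the singular set from above and below, and find the sharp Sobolev criterion for smoothness.

## 1. Introduction

Let $2\le k\le n$, $0\le l<k$ and $q=k-l$. Let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. We consider

$$\frac{\sigma_k}{\sigma_l}(D^2u)=f(x),\qquad D^2u\in\Gamma_k\quad\text{in }\Omega\subset\mathbb R^n,\tag{1.1}$$

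where $f\in C^{1,1}(\Omega)$ and $\inf f>0$. A *solution* means a continuous admissible viscosity solution. Its *singular set* $\Sigma$ consists of the points near which $u$ is not $C^2$. Off $\Sigma$, the solution is smooth if $f$ is.

### Known results

For $q\le2$, pointwise interior Hessian estimates hold. They were proved for convex or semiconvex solutions by Lu [Lu], Fung [Fu], Dong–Zhang [DZ] and others. Convexity was removed by Li–Wu [LW1] for $\sigma_2$, and by Qiu–Yan [QY] and Li–Wu [LW2] for quotients with constant $f$.

For $q\ge3$ there are singular solutions, due to Pogorelov, Urbas [Ur] and Lu [Lu]. The question is then what regularity survives. The best results known to me are the following.

* **Monge–Ampère equation.** Mooney [M1, M2] proved that $\mathcal H^{n-1}(\Sigma)=0$ and that $D^2u\in L\log^\varepsilon L$ for some small $\varepsilon>0$. He showed that $L\log^ML$ fails for some large $M$.
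* **$k$-Hessian equation ($l=0$).** Chou–Wang [CW] proved the Pogorelov estimate. Hu [Hu] proved $\mathcal H^{n-1}(\Sigma)=0$ for convex solutions. Lyu [Ly] proved $W^{2,1}$ regularity without convexity, and full regularity of $W^{2,k(k-1)/2}$ solutions (see also [JLZ], and [CM] for $k=n$).
* **Quotients ($l\ge1$).** For $k=n$, Lu–Tsai [LuT] proved a Pogorelov estimate and the sharp Sobolev criterion.

### Main results

**Theorem 1 (interior Hessian estimate).**

(a) *Every solution of (1.1) belongs to $W^{2,1}_{\rm loc}$. If $u$ is bounded and $\Omega'\Subset\Omega$, then*

$$\int_{\Omega'}|D^2u|\log^2(2+|D^2u|)\,dx\le C\big(n,\Omega',\Omega,\|u\|_{L^\infty},\|f\|_{C^{1,1}},\inf f\big).$$

(b) *The same estimate holds for convex Alexandrov solutions of $\Lambda^{-1}\le\det D^2u\le\Lambda$, with $C=C(n,\Omega',\Omega,\|u\|_{L^\infty},\Lambda)$.*

(c) *For $3\le k\le n$ and every $\beta>2$, there is a convex solution of $\sigma_k(D^2u)=1$ with $|D^2u|\log^\beta(2+|D^2u|)\notin L^1_{\rm loc}$.*

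A continuous function is *$k$-convex* if its Hessian lies in $\overline\Gamma_k$ in the viscosity sense.

**Theorem 2 (Pogorelov's theorem for all quotients).** *Let $u$ solve (1.1).*

(a) *Let $D\Subset\Omega$ be open. Let $v\in C(\overline D)$ be $k$-convex in $D$, with $v\le u$ on $\partial D$. Then $\Sigma\cap\{v>u\}=\emptyset$.*

(b) *If $q\le2$, then $\Sigma=\emptyset$, and $\sup_{\Omega'}|D^2u|\le C$ with $C$ as in Theorem 1(a).*

**Theorem 3 (size of the singular set).** *Let $u$ solve (1.1) with $q\ge3$.*

(a) *$\operatorname{dist}(\cdot,\Sigma)^{-1}\in L^1_{\rm loc}(\Omega)$. Hence $\Sigma$ locally has zero $(n-1)$-dimensional Minkowski content, and $\mathcal H^{n-1}(\Sigma)=0$.*

(b) *If $l\ge1$, then $\mathcal H^{n-2}(\Sigma)=0$.*

(c) *If $l\ge1$ and $u$ is convex (automatic for $k=n$), then*
$$\dim_{\mathcal H}\Sigma\le n-\frac{2(k-1)}{k-l}.$$

(d) *If $x\in\Sigma$ and $B_r(x)\subset\Omega$, then $\mathcal H^{n-k+1}(\Sigma\cap B_r(x))\ge c(n)r^{n-k+1}$.*

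**Theorem 4 (Sobolev criterion).** *Let $u$ solve (1.1) with $q\ge3$. If $\Delta u\in L^p_{\rm loc}$ with $p=(k-1)(k-l)/2$, then $\Sigma=\emptyset$.*

The exponents in Theorems 3(c), 3(d) and 4 are optimal. The dimension in 3(a) is optimal for $l=0$, and the one in 3(b) is optimal for $l=1$.

Theorem 1 closes the gap between Mooney's exponents $\varepsilon$ and $M$. Theorem 3(a) extends the theorems of Mooney and Hu to nonconvex solutions and to Minkowski content. Theorems 2(a) and 4 are new for $1\le l<k<n$, $q\ge3$. Theorem 2(b) is a by-product, which extends [QY, LW2] to variable $f$.

Two questions are not settled here: the optimal integrability of $D^2u$ when $l\ge1$, and whether convexity is needed in 3(c) when $l\ge2$.

### The method

We do not prove a Jacobi inequality for $\log|D^2u|$. Instead we construct a second solution $U>u$ of the *same* equation such that
$$|D^2u|\le C(U-u)^{-5}.$$
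By concavity, $g=-\log(U-u)$ satisfies a Jacobi inequality, and it dominates $\log|D^2u|$. Integral estimates for $g$ hold for every $q$, even when $g$ cannot be bounded pointwise.

Using the gap to a comparison solution is an idea of [LW1, QY], where the gap is bounded below for $q\le2$. Our integrations by parts descend from Warren–Yuan [WY].

## 2. Preliminaries

Put $F=(\sigma_k/\sigma_l)^{1/q}$ and $\psi=f^{1/q}$. The function $F$ is elliptic, concave and $1$-homogeneous on $\Gamma_k$, and extends continuously by zero to $\partial\Gamma_k$. Hence

$$F(B)\le F^{ij}(A)B_{ij}\qquad(A\in\Gamma_k,\ B\in\overline\Gamma_k).\tag{2.1}$$

A continuous $u$ is a solution if two conditions hold at contact points. Every upper $C^2$ test function has Hessian in $\overline\Gamma_k$ and $F\ge\psi$. Every lower test function with Hessian in $\Gamma_k$ has $F\le\psi$.

At a diagonal matrix with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, write
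$$F_i=F^{ii},\qquad \mathcal F=\sum F_i\ge F(I),\qquad S=\sum F_i\lambda_i^2 .$$
Let $(\lambda|i)$ denote $\lambda$ with $\lambda_i$ deleted. For $\lambda\in\Gamma_k$ we use the following standard facts [LiT, Wa]:

$$|\lambda|\le\sigma_1,\quad\lambda_k>0,\quad \sigma_j\approx\lambda_1\cdots\lambda_j,\quad\sigma_j(\lambda|i)\ge c\,\sigma_j\qquad(j\le k-1,\ i\ge k).\tag{2.2}$$

For $1\le j\le k$, the Newton tensor $\sigma_j^{ab}$ is positive definite on $\Gamma_k$, with trace $(n-j+1)\sigma_{j-1}$. It is weakly divergence free along Hessians of $C^{1,1}$ functions. Integration by parts and induction on $j$ give, for $k$-convex $v\in C^{1,1}$ and compact $K$ in its domain,

$$\int_K\sigma_j(D^2v)\le C(K,\|Dv\|_\infty)\qquad(j\le k).\tag{2.3}$$

We also use three classical theorems.

* In a ball, the Dirichlet problem for (1.1) with smooth data has a smooth admissible solution [CNS, Tr].
* Smooth solutions satisfy an interior gradient estimate in terms of $\|u\|_\infty$, $\|f\|_{C^1}$ and $\inf f$ [CW, Ch].
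* A Hessian bound implies an interior $C^{2,\alpha}$ bound (Evans–Krylov).

By the first theorem and comparison, every solution is locally a uniform limit of smooth solutions $u_j$, whose right sides are mollifications of $f$.

All our statements are local, and $u\mapsto r^{-2}u(x_0+rx)$ preserves the form of (1.1). So we work near $\overline B_{10}$. **In §§3–5, $u$ and $f$ are smooth.** Unless stated otherwise, $c$ and $C$ depend only on $n$, $\|u\|_\infty$, $\|f\|_{C^{1,1}}$ and $\inf f$. In particular $|Du|\le C$ in $B_9$. We write $v_r$ for mollification by a fixed radial kernel that is positive exactly on $B_r$.

**Lemma 2.1.** *Let $A=\operatorname{diag}(\lambda)\in\Gamma_k$ with $c\le F(A)\le C$. Put*
$$P^{ij}=\sigma_k^{ij}-F^q\sigma_l^{ij}=qF^{q-1}\sigma_lF^{ij},\qquad m=\min(l+1,k-1).$$

(a) *$(\sigma_j^{ii})^2\le C\sigma_jP^{ii}$ for all $i$ and $1\le j\le m$.*

(b) *$F(A+\sigma_1e\otimes e)^q\ge F(A)^q+c/\sigma_l$ for every unit vector $e$.*

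(c) *Suppose $S\le K\mathcal F$, and either $q\le2$ or $\mathcal F\le K$. Then, with constants depending also on $K$,*
$$\lambda_n\ge-C,\qquad F_i(1+\lambda_i^2)\ge c\mathcal F\ \text{ for all } i,\qquad\prod_i(1+|\lambda_i|)\le C\sigma_m .$$

*Proof.* By Newton's inequalities, the ratios $\rho_j=\sigma_j/\sigma_{j-1}$, $1\le j\le k$, decrease in $j$. Since $\rho_{l+1}\cdots\rho_k=F^q$, we have $\rho_k\le F\le\rho_{l+1}$. Therefore

$$\sigma_j\le C\sigma_{j'}\qquad(0\le j\le j'\le l+1).\tag{2.4}$$

Fix $i$ and put $s_j=\sigma_j(\lambda|i)$, with $s_{-1}=0$. Then $\sigma_j=\lambda_is_{j-1}+s_j$, and $s_j>0$ for $0\le j<k$. Newton's inequalities give $s_js_{j-2}\le(1-c)s_{j-1}^2$. We claim that

$$s_{j-1}\ge\frac{\sigma_j}{\lambda_i^++\rho_j}\quad(1\le j\le k),\qquad s_{j-1}\le\frac{(n+1)\sigma_j}{\lambda_i^++\rho_j}\quad(1\le j<k).\tag{2.5}$$

If $\lambda_i\ge0$, Newton's inequality gives $s_j\sigma_{j-1}\le s_{j-1}\sigma_j$, so $\sigma_j\le(\lambda_i+\rho_j)s_{j-1}$. If $\lambda_i<0$, then $s_{j-1}\ge\sigma_{j-1}$. This proves the first bound. The second follows from $\lambda_i^+s_{j-1}\le\sigma_j$ and $s_{j-1}\le n\sigma_{j-1}$.

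Next, $\sigma_lP^{ii}=s_ls_{k-1}-s_ks_{l-1}\ge c\,s_ls_{k-1}$. Thus

$$s_{k-1}\ge P^{ii}\ge\frac{c\,s_ls_{k-1}}{\sigma_l}\ge\frac{c\,\sigma_{l+1}}{(\lambda_i^++\rho_{l+1})(\lambda_i^++\rho_k)}.\tag{2.6}$$

(a) Combine (2.4)–(2.6), using $\rho_j\ge\rho_{l+1}\ge\rho_k$.

(b) Let $t=\sigma_1$, and let $\mathbf e_i$ be the coordinate vectors. For every $j$,
$$\sigma_j(A+te\otimes e)=\sum_i(e\cdot\mathbf e_i)^2\,\sigma_j(\lambda+t\mathbf e_i).$$
So it suffices to take $e=\mathbf e_i$. The vector $\lambda+t\mathbf e_i$ is a convex combination of $\lambda+t\mathbf e_1$ and a permutation of it. By concavity it suffices to take $i=1$. Then
$$F(\lambda+t\mathbf e_1)^q-F(\lambda)^q=\frac{tP^{11}}{\sigma_l+ts_{l-1}}.$$
Here $tP^{11}\ge c$ by (a) with $j=1$, and $ts_{l-1}\le n\lambda_1s_{l-1}\le n\sigma_l$.

(c) For $i\ge k$, (2.2) and (2.6) give $F_i\approx\mathcal F\approx\sigma_{k-1}/\sigma_l\approx1/\rho_k$. Hence $|\lambda_i|\le C$ for $i\ge k$, and $\prod(1+|\lambda_i|)\le C\sum_{j<k}\sigma_j$. For $i<k$, (2.6) gives
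$$F_i\ge\frac{c\rho_{l+1}}{(\lambda_i+\rho_{l+1})(\lambda_i+\rho_k)}\ge\frac c{1+\lambda_i^2}.$$

Suppose $\mathcal F\le C$, which is automatic for $q=1$. The second assertion follows from the last display. Also all $\rho_j\ge c$, so $\sigma_j\le C\sigma_k\le C\sigma_l\le C\sigma_m$ for $j<k$.

Suppose $q=2$. Then $\lambda_i\ge c\rho_{k-1}$ for $i<k$ by (2.2), and $\rho_{k-1}\approx1/\rho_k\approx\mathcal F$. So the display gives $F_i\lambda_i^2\ge c\mathcal F$. Finally, $\sigma_j\le C\sigma_{k-1}=C\sigma_m$ for $j<k$ by (2.4). ∎

## 3. Two envelopes

For $A\in\overline\Gamma_k$ define
$$G(A)=\min\Big\{2F(A),\ \min_{|e|=1}F\big(A+\sigma_1(A)\,e\otimes e\big)\Big\}.$$
This definition is modelled on the $\mathcal C$-subsolutions of [Sz]. The function $G$ is continuous, concave and $1$-homogeneous, and $F\le G\le2F$.

Let $\varphi$ be either $0$ or $\psi$. Call a continuous $v$ a *$\varphi$-subsolution* if $D^2v\in\overline\Gamma_k$ and $G(D^2v)\ge\varphi$ in the viscosity sense. The $0$-subsolutions are the $k$-convex functions.

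By concavity and homogeneity, this condition is a family of inequalities $a^{ij}v_{ij}\ge\varphi$ with constant positive definite coefficients. For these, the viscosity and distributional senses agree. So the class is closed under maxima, convex combinations and uniform limits. Also $G(D^2v_r)\ge\varphi_r$. The same remarks apply to $F$.

**Lemma 3.1.** *Let $R\in\{\frac12,3\}$. There is a $\varphi$-subsolution $w\in C^{1,1}(B_{3R})$ with the following properties.*

1. *$w\ge u$, $\,w=u$ outside $B_{2R}$, and $|Dw|\le C$.*
2. *Let $D\subset B_R$ be open and let $v\in C(\overline D)$ be a $\varphi$-subsolution in $D$. If $v\le w$ on $\partial D$, then $v\le w$ in $D$.*
3. *$G(D^2w)=\varphi$ almost everywhere in $B_R$.*

*When $\varphi=0$, only the smoothness and $k$-convexity of $u$ are used, and $C=C(n,\|Du\|_\infty)$.*

*Proof.* Choose $0\le\chi\in C_c^\infty(B_{2R})$ equal to $1+\operatorname{osc}_{B_{3R}}u$ on $B_R$. Let $\mathcal V$ be the class of $\varphi$-subsolutions $v$ in $B_{3R}$ with $u\le v\le u+\chi$. Put $w=\sup\mathcal V$ and $b=|x|^2-10R^2$.

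For $v\in\mathcal V$ and small $z$, the function $v(\cdot+z)+C|z|b$ is a subsolution below $u+\chi$ in $B_{5R/2}$. Its maximum with $u$, extended by $u$, belongs to $\mathcal V$. Hence $w(x+z)\le w(x)+C|z|$. This proves (1), and Dini's theorem then gives $w\in\mathcal V$.

Apply the same argument to $\frac12\big(w(\cdot+z)+w(\cdot-z)\big)+C'|z|^2b$, where $C'$ may depend on $\|u\|_{C^2}$. It shows that $w$ is semiconcave. Since $w$ is also subharmonic, $w\in C^{1,1}$. We never use the size of this norm.

For (2), extend $\max(w,v-\varepsilon)$ by $w$ outside $D$. This is a subsolution. By subharmonicity it is at most $\sup_{B_{3R}}u$, which is less than $u+\chi$ in $B_R$. So it belongs to $\mathcal V$, and $v-\varepsilon\le w$.

For (3), suppose $w$ has a second order Taylor polynomial $Q$ at $x_0\in B_R$ with $G(D^2Q)>\varphi(x_0)$. Then $Q+\varepsilon(r^2/2-|x-x_0|^2)$ contradicts (2) on $B_r(x_0)$, for small $\varepsilon$ and then small $r$. ∎

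For such a $w$, put
$$A_j^{ab}=\int_0^1\sigma_j^{ab}\big((1-t)D^2u+tD^2w\big)\,dt .$$
These tensors are nonnegative and divergence free. They are bounded in $L^1_{\rm loc}$ by (2.3), and

$$A_j^{ab}(w-u)_{ab}=\sigma_j(D^2w)-\sigma_j(D^2u).\tag{3.1}$$

**Lemma 3.2.** *Let $u$ be smooth with $D^2u\in\Gamma_k$. Take $\varphi=0$ and $R=\frac12$, and put $h=w-u$. Then $h>0$ in $B_{1/2}$, and for compact $K\subset B_{1/2}$,*

$$\int_K\Big(\frac{\sigma_k(D^2u)}h+\frac{\sigma_k(D^2u)}{\Delta u}|D\log h|^2\Big)\le C(n,K,\|Du\|_\infty).\tag{3.2}$$

*Proof.* Positivity follows from Lemma 3.1(2) with $v=u+\varepsilon(\frac14-|x|^2)$.

In $B_{1/2}$ we have $A_k^{ab}h_{ab}=-\sigma_k(D^2u)$. Multiply by $\chi^2/h$, where $\chi$ is a cutoff, and integrate by parts:
$$\int\chi^2\frac{\sigma_k}h+\int\chi^2A_k(D\log h,D\log h)=2\int\chi A_k(D\log h,D\chi).$$
By Cauchy–Schwarz, the left side is at most $4\int A_k(D\chi,D\chi)\le C$.

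Gårding's inequality gives $\sigma_k^{ab}(X+Y)\ge\sigma_k^{ab}(X)$ for $X,Y\in\overline\Gamma_k$. Together with (2.5), which holds on all of $\Gamma_k$, this yields
$$A_k\ge\tfrac1k\sigma_k^{ab}(D^2u)\ge\frac{\sigma_k(D^2u)}{2k\,\Delta u}I.\qquad∎$$

## 4. The companion solution and the Hessian estimate

**Proposition 4.1.** *Let $0<\varepsilon\le e^{-2}$. There is a smooth solution $U$ of (1.1) in $B_2$, with $u<U\le u+\varepsilon$, such that $g=-\log(U-u)\ge2$ satisfies*

$$|D^2u|\le Ce^{5g},\tag{4.1}$$

$$F^{ij}(D^2U)\,g_{ij}\ge F^{ij}(D^2U)\,g_ig_j,\tag{4.2}$$

$$\int_{B_1}\big(g\,\sigma_m(D^2U)+g^2\Delta u\big)\le C_\varepsilon.\tag{4.3}$$

*Proof.* Let $w$ be the envelope with $\varphi=\psi$ and $R=3$. Put $H=w-u$.

**Step 1: if $\delta=H(x_0)>0$, then $|D^2u(x_0)|\le C\delta^{-5}$.**

This is a quantitative form of the computation in [CW, SUW]. Let $L=F^{ij}(D^2u)\partial_{ij}$. On $B_8$ put
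$$\eta=w_r-u+\theta|x|^2-\delta/2,\qquad\theta=c_1\delta,\quad r=c_2\theta .$$
For small $c_1,c_2$ we have $\{\eta>0\}\subset B_6$, $\ \eta(x_0)\ge\delta/2$ and $|\eta|+|D\eta|\le C$.

Work at a point where $D^2u$ is diagonal. By (2.1) and the definition of $G$,
$$Lw_r+F_1\Delta w_r\ge\psi_r\ge\psi-Cr.$$
Also $Lu=\psi$ and $\Delta w_r\le C/r$. So, for small $c_2$,

$$L\eta\ge c\delta-CF_1/\delta.\tag{4.4}$$

Maximize $\eta^4u_{\xi\xi}\,e^{a|Du|^2/2}$ over $\{\eta>0\}$ and $|\xi|=1$, with $a>0$ to be chosen. At the maximum point, take $D^2u$ diagonal and $\xi=\mathbf e_1$. Put $b_i=u_{11i}/\lambda_1$. Then $b_i+4\eta_i/\eta+au_i\lambda_i=0$, and

$$0\ge\frac{Lu_{11}}{\lambda_1}-\sum F_i\Big(b_i^2+4\frac{\eta_i^2}{\eta^2}\Big)+4\frac{L\eta}\eta+aS-Ca.\tag{4.5}$$

Let $J=\{i:F_i\ge8F_1,\ \lambda_i\ge-\lambda_1/6\}$. Differentiate the equation twice and use concavity:
$$\frac{Lu_{11}}{\lambda_1}\ge-\frac C{\lambda_1}+2\sum_{i\in J}\frac{F_i-F_1}{\lambda_1-\lambda_i}\lambda_1b_i^2\ge-\frac C{\lambda_1}+\frac32\sum_{i\in J}F_ib_i^2 .$$

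The first order condition gives
$$b_i^2+4\frac{\eta_i^2}{\eta^2}\le\min\Big\{\frac32b_i^2,\ \frac C{\eta^2}\Big\}+Ca^2\lambda_i^2 .$$
Use the first alternative for $i\in J$. For $i\notin J$ use the second, together with $F_i\le36S/\lambda_1^2$. Since $\eta,\delta\le C$, (4.4) and (4.5) yield
$$0\ge\Big(c\delta-Ca-\frac C{\lambda_1}\Big)+S\Big(a-Ca^2-\frac C{\delta\eta^2\lambda_1^2}\Big).$$

Take $a=c_3\delta$ with $c_3$ small. One of the two brackets is nonpositive, and in either case $\eta\lambda_1\le C/\delta$. Thus $\eta^4\lambda_1\le C/\delta$ throughout $\{\eta>0\}$. Evaluating at $x_0$ proves the claim.

**Step 2: $H$ is not small everywhere.** We follow the seed argument of [QY].

Almost everywhere in $B_3$ we have $G(D^2w)=\psi$, so $\psi/2\le F(D^2w)\le\psi$. If $F(D^2w)=\psi/2$, use $\sigma_l\ge c$. Otherwise use Lemma 2.1(b). In both cases,
$$(f\sigma_l-\sigma_k)(D^2w)\ge c.$$
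Fix a nonzero $0\le\chi\in C_c^\infty(B_3\setminus\overline B_2)$. By (3.1) and two integrations by parts,
$$c\le\int H\big(A_l^{ab}(\chi f)_{ab}-A_k^{ab}\chi_{ab}\big)\le C\max_{\operatorname{supp}\chi}H .$$
Since $|DH|\le C$, there are a controlled $s\in(0,1)$ and a point $y$ with $2<|y|<3$ such that $H\ge s$ on $\overline B_s(y)$.

**Step 3: construction of $U$.**

Let $B=B_{|y|}(0)$. Fix a smooth convex function $\gamma$ on $\mathbb R$ with $\gamma=0$ on $(-\infty,0]$ and $0<\gamma\le1$ on $(0,1]$. Put
$$\zeta(x)=\varepsilon s\,\gamma\big(x\cdot y/|y|-|y|+s^2/6\big).$$
On $\overline B$ this convex function vanishes outside $B_s(y)$. Hence $0\le\zeta\le\min(\varepsilon,H)$ there.

Let $U$ solve (1.1) in $B$ with $U=u+\zeta$ on $\partial B$. By comparison and Lemma 3.1(2),
$$u+\zeta\le U\le\min(u+\varepsilon,w).$$
By (2.1), $F^{ij}(D^2U)(U-u)_{ij}\le0$. The strong maximum principle gives $U>u$ in $B$, and (4.2) follows. Step 1 and $U-u\le H$ give (4.1).

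Moreover, $g\le-\log\zeta\le C_\varepsilon$ on a ball whose radius and distance from $\partial B$ are bounded below.

**Step 4: integral estimates.**

In this step $\sigma_j$ and $P^{ab}$ are evaluated at $D^2U$. All bounds are on compact subsets of $B$, with constants depending on $\varepsilon$ and the distance to $\partial B$. We have $|DU|\le C$ and (2.3). The letter $\chi$ denotes nested cutoffs.

Put $E=P^{ab}g_ag_b$. Lemma 2.1(a) gives

$$|\sigma_j^{ab}g_b|\le C(\sigma_jE)^{1/2}\qquad(1\le j\le m).\tag{4.6}$$

Also $\operatorname{tr}P\le n\sigma_{k-1}$ and $\partial_bP^{ab}=-f_b\sigma_l^{ab}$, where $l\le m$. By (4.2),
$$\int\chi^2E\le\int\chi^2P^{ab}g_{ab}\le C\int\big(\sigma_{k-1}^{1/2}|D\chi|+\sigma_l^{1/2}\chi\big)\chi E^{1/2}.$$
Thus $\int E\le C$.

The case $j=1$ of (4.6) reads $|Dg|\le C(\sigma_1E)^{1/2}$. So $\int|Dg|\le C$. Poincaré's inequality and the end of Step 3 give $\int g\le C$.

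For $1\le j\le m$,
$$j\int\chi g\sigma_j=-\int\sigma_j^{ab}U_a(\chi g)_b\le C\int|D\chi|\,g\sigma_{j-1}+C\int\chi(\sigma_jE)^{1/2}.$$
By induction, $\int g\sigma_m\le C$.

Finally, suppose $g$ is bounded in $L^p_{\rm loc}$ for some $p\in[1,2]$. Put $I=\int\chi^2g^p\Delta U$. Since $g^{2p-2}\le g^p$,
$$I\le C\int|D(\chi^2g^p)|\le C+C\int\chi^2g^{p-1}(\sigma_1E)^{1/2}\le C+CI^{1/2}.$$
So $g^p$ is bounded in $W^{1,1}_{\rm loc}$, and $g$ is bounded in $L^{pn/(n-1)}_{\rm loc}$. After finitely many steps we may take $p=2$. Then
$$\int\chi^2g^2\Delta u\le C\int|D(\chi^2g^2)|\le C.\qquad∎$$

**Proof of Theorem 1(a).** For smooth solutions, take $\varepsilon=e^{-2}$. By (4.1),
$$|D^2u|\log^2(2+|D^2u|)\le Cg^2\Delta u,$$
and (4.3) applies. The function $t\log^2(2+t)$ is convex and superlinear. So the estimate, and membership in $W^{2,1}_{\rm loc}$, pass to uniform limits. ∎

**Proof of Theorem 1(b).** By approximation and scaling, assume $u$ is smooth and $|Du|\le C$ in $B_{4n}$. Let $h=w-u$ be as in Lemma 3.2 with $k=n$, and extend $w$ by $u$.

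By (3.2), both $1/h$ and $|D\log h|^2/\Delta u$ are bounded in $L^1_{\rm loc}(B_{1/2})$. Hence $I=\int\chi^2\Delta u\log^2h$ satisfies
$$I\le C\int|D(\chi^2\log^2h)|\le C+CI^{1/2}.$$
So $I\le C$.

Fix $x_0\in B_{1/4}$ and put $\delta=h(x_0)$. Extend $u$ to a convex superlinear function on $\mathbb R^n$. By [Ca], there is an affine function $\pi$ with $\pi(x_0)=u(x_0)+\delta/2$ such that $D=\{u<\pi\}$ has centroid $x_0$. Thus $x_0+z\in D$ implies $x_0\pm z/n\in D$.

If $|z|=2n$, then $w=u<\pi$ at the two points $x_0\pm z/n$. Convexity of $w$ gives $w(x_0)<\pi(x_0)$, which is false. So $D\subset B_{2n}(x_0)$. The slope of $\pi$ is a value of $Du$ in $D$, so also $B_{c\delta}(x_0)\subset D$.

The theorem of De Philippis–Figalli–Savin [DFS] gives a universal interior $W^{2,1+\epsilon}$ bound, with $\epsilon=\epsilon(n,\Lambda)$, for solutions vanishing on the boundary of a normalized convex set. The affine map normalizing $D$ and its inverse have norms at most $C/\delta$. Hence, for some $N_0$,
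$$\int_{B_{c\delta/2}(x_0)}(\Delta u)^{1+\epsilon}\le C\delta^{-N_0}.$$
Cover $\{\delta\le h<2\delta\}\cap B_{1/4}$ by $C\delta^{-n}$ such balls and sum over dyadic $\delta$. For some $N$,
$$\int_{B_{1/4}}h^N(\Delta u)^{1+\epsilon}\le C.$$
Separating the cases $\Delta u\le h^{-2N/\epsilon}$ and $\Delta u>h^{-2N/\epsilon}$, we get
$$\Delta u\log^2(2+\Delta u)\le C\Delta u\,(1+\log^2h)+Ch^N(\Delta u)^{1+\epsilon}.$$
The right side has bounded integral over $B_{1/4}$. ∎

## 5. A Pogorelov estimate

**Proposition 5.1.** *Let $v\in C^\infty(\overline B_1)$ and $\theta>0$ satisfy $v\le u-\theta$ on $\partial B_1$. If $q\ge3$, assume also $D^2v-\theta I\in\overline\Gamma_k$. Then $|D^2u|\le C$ on $\{v\ge u+\theta\}$, where $C$ depends also on $\theta$ and $\|v\|_{C^2}$.*

*Proof.* Assume this set is nonempty. Take $U$ and $g$ from Proposition 4.1, with $\varepsilon=\min(\theta/2,e^{-2})$. In this proof $L$, $F_i$, $\mathcal F$, $S$ and $\lambda_i$ refer to $D^2U$.

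Fix a controlled $a>0$ with $a|DU|^2\le\theta/2$ on $\overline B_1$. Put
$$\eta=v-U+a|DU|^2 .$$
Then $\eta<0$ on $\partial B_1$, and $\eta\ge\theta/2$ on $\{v\ge u+\theta\}$. On $\{\eta>0\}$ let $\Psi=\log g+n\log\eta$. By (4.1), it suffices to bound $M=\max e^\Psi$.

Let $\beta,\tau\in(0,1]$, to be chosen in this order. For each $|\xi|\le\beta$, maximize $\Psi-\xi\cdot(x+\tau DU)$. Let $\mathcal C\subset\{\eta>0\}$ be the compact set of all the maximum points. At such a point,
$$g\eta^n\ge cM,\qquad D\Psi=(I+\tau D^2U)\xi,\qquad B:=-D^2\Psi+\tau\xi_pD^2U_p\ge0 .$$

Diagonalize $D^2U$ there. By (4.2) and $g\ge2$, we have $L\log g\ge\sum F_ig_i^2/g^2$. The first order condition gives
$$n\frac{\eta_i^2}{\eta^2}=\frac1n\Big((1+\tau\lambda_i)\xi_i-\frac{g_i}g\Big)^2\le\frac{g_i^2}{g^2}+2\beta^2(1+\lambda_i^2).$$
Since $LU_p=\psi_p$ and $\mathcal F\ge c$, it follows that

$$0\le\sum F_iB_{ii}\le-n\frac{L\eta}\eta+C\beta(\mathcal F+S).\tag{5.1}$$

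Now $L\eta\ge Lv+2aS-C$ and $\eta\le C$. Hence
$$Lv+2aS\le C+C\beta(\mathcal F+S).$$
Always $Lv\ge-C\mathcal F$. If $q\ge3$, then $Lv\ge\theta\mathcal F$. Fix $\beta$ small. We obtain $S\le K\mathcal F$, and also $\mathcal F\le K$ if $q\ge3$. The constant $K$ does not depend on $\tau$.

So Lemma 2.1(c) applies on $\mathcal C$. Fix $\tau$ so that $1+\tau\lambda_n\ge\frac12$ there. Then $1+\tau\lambda_i\approx1+|\lambda_i|$. By (5.1), $\sum F_iB_{ii}\le C\mathcal F/\eta$, and therefore
$$B_{ii}\le C(1+\lambda_i^2)/\eta .$$

The map $Z=(I+\tau D^2U)^{-1}D\Psi$ is smooth near $\mathcal C$, and $Z(\mathcal C)$ contains the ball of radius $\beta$. On $\mathcal C$ we have $(I+\tau D^2U)DZ=-B$. By Hadamard's inequality and Lemma 2.1(c),
$$|\det DZ|\le C\eta^{-n}\prod(1+|\lambda_i|)\le\frac CM\,g\,\sigma_m(D^2U).$$
The area formula and (4.3) give $\beta^n\le C/M$. ∎

**Proof of Theorem 2(b).** Apply Proposition 5.1 to the smooth approximations, with $\theta=1$ and $v=(2\|u\|_\infty+4)(1-2|x|^2)$. This bounds their Hessians in $B_{1/2}$. Then use Evans–Krylov. ∎

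## 6. The singular set: description and upper bounds

From now on $u$ is a viscosity solution near $\overline B_{10}$, with smooth approximations $u_j$. Let $w_j$ be their envelopes with $\varphi=0$ and $R=\frac12$, and put $h_j=w_j-u_j$.

Along a subsequence, $w_j\to w$ uniformly. The limit is Lipschitz and $k$-convex, equals $u$ outside $B_1$, and has property (2) of Lemma 3.1. Put $h=w-u\ge0$.

**Lemma 6.1.** *In $B_{1/2}$, $\ \Sigma=\{h=0\}$.*

*Proof.* Suppose $\delta=h(x_0)>0$. Take $v=w_r+\theta|x|^2-\delta/2$ with $r$ and $\theta$ small. For large $j$, Proposition 5.1 bounds $D^2u_j$ uniformly near $x_0$. Hence $x_0\notin\Sigma$.

Conversely, suppose $u$ is $C^2$ near $x_0$. Then $u+\varepsilon(r^2-|x-x_0|^2)$ is $k$-convex in $B_r(x_0)$ for small $\varepsilon$ and $r$. Property (2) gives $h(x_0)>0$. ∎

**Proof of Theorem 2(a).** Suppose $v>u$ somewhere on $\Sigma\cap D$. For small $\varepsilon$, the maximum of $v+\varepsilon|x|^2-u$ over $\Sigma\cap\overline D$ is attained at some $x_1\in D$. After adding an affine function to $v$, we have
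$$v(x_1)=u(x_1),\qquad v-u\le-\varepsilon|x-x_1|^2\ \text{ on }\Sigma\cap D.$$

Construct $h$ around $x_1$, and let $B$ be a small ball centred at $x_1$. By Lemma 6.1, there is $\kappa>0$ with $v-u+\kappa<0$ on $\partial B\cap\{h=0\}$. By compactness, $t(v-u+\kappa)\le h$ on $\partial B$ for some $t\in(0,1)$.

Apply property (2) to the $k$-convex function $(1-t)u+t(v+\kappa)$. It gives $h(x_1)\ge t\kappa>0$, contradicting $x_1\in\Sigma$. ∎

**Proof of Theorem 3(a) and (b).** Normalize so that $0\in\Sigma$. By Lemma 6.1, $h\le C\operatorname{dist}(\cdot,\Sigma)$ in $B_{1/4}$. By (2.4), $\sigma_k(D^2u_j)\ge c$. So (3.2) and Fatou's lemma give $1/h\in L^1_{\rm loc}(B_{1/2})$. Hence $\operatorname{dist}(\cdot,\Sigma)^{-1}$ is integrable on $B_{1/4}$, and
$$|\{\operatorname{dist}(\cdot,\Sigma)<r\}\cap B_{1/4}|=o(r).$$
This proves (a).

If $l\ge1$, (2.4) gives $\sigma_k(D^2u_j)\ge c\Delta u_j$. Then (3.2) shows that $\log h\in W^{1,2}_{\rm loc}(B_{1/2})$. By [EG, §2.4.3], for $\mathcal H^{n-2}$-almost every $x$,
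$$r^{2-n}\int_{B_r(x)}|D\log h|^2\to0\quad\text{as }r\to0.$$
At such a point, Poincaré's inequality shows that the means of $\log h$ over $B_r(x)$ and $B_{r/2}(x)$ differ by $o(1)$. So the mean over $B_r(x)$ is $o(|\log r|)$. But if $x\in\Sigma$, then $\log h\le\log(Cr)$ on $B_r(x)$. Hence such points are not in $\Sigma$, which proves (b). ∎

**Proof of Theorem 3(c).** Put $s=n-2(k-1)/q$.

*Contact sets.* Let $x\in\Sigma$, and let $\pi$ be a supporting affine function of $u$ at $x$. As in [M3], we first show that $\dim\{u=\pi\}\ge n-k+1$.

Otherwise this set lies in $x+V$ with $\dim V=n-k$. Write $y-x=z'+z''$ with $z'\perp V$ and $z''\in V$. The function
$$\pi+\varepsilon(K|z'|^2-|z''|^2+r^2/2)$$
is $k$-convex for large $K$. For small $\varepsilon$ it lies below $u$ on $\partial B_r(x)$. This contradicts Theorem 2(a).

So $\Sigma\cap\overline B_1$ is the union of the compact sets $\Sigma_N$ of those points for which some contact set contains an $(n-k+1)$-disc of radius $1/N$ inside $\overline B_2$.

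Suppose $\dim_{\mathcal H}\Sigma_N>s$. By Frostman's lemma, $\Sigma_N$ carries a probability measure $\nu$ with $\nu(B_r(y))\le Cr^{s+\epsilon}$ for all $y,r$ and some $\epsilon>0$. Constants below may depend on $N$ and $\nu$. The counting argument that follows is related to the duality for Macbeath regions in [AAFM].

*Approximate subdifferentials.* Put $v=u+|x|^2$. For small $t>0$ and $x\in\overline B_1$, let
$$\partial_tv(x)=\{p:\ v(y)\ge v(x)+p\cdot(y-x)-t\ \text{ for all }y\in\overline B_3\}.$$
These convex sets lie in a fixed ball, and each contains a ball of radius $2\sqrt t$. By John's lemma there is a centred ellipsoid $E_x$ with
$$p_x+E_x\subset\partial_tv(x)\subset p_x+nE_x .$$
Write its semiaxes as $\sqrt{t\mu_i}$, where $\mu_1\ge\dots\ge\mu_n\ge c$. The scaled polar $T_x=tE_x^\circ$ has semiaxes $\sqrt{t/\mu_i}$.

We claim that

$$t\,\mu_{l+1}\cdots\mu_{k-1}\ge c\qquad(x\in\Sigma_N).\tag{6.1}$$

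Take the supporting function $\pi$ from the definition of $\Sigma_N$. Put $p_0=D\pi+2x$ and
$$\tilde v(z)=v(x+z)-v(x)-p_0\cdot z\ge(u-\pi)(x+z)\ge0.$$
Suppose $\tilde v(z)>t$ for some $z\in T_x/(3n)$, and let $\xi$ be a subgradient of $\tilde v$ at $z$. Then $\kappa=t/(\xi\cdot z)\in(0,1)$, and $\tilde v(y)\ge\kappa\tilde v(y)\ge\kappa\xi\cdot y-t$. So both $p_0$ and $p_0+\kappa\xi$ lie in $\partial_tv(x)$, and $\kappa\xi\in2nE_x$. This gives $t=\kappa\xi\cdot z\le2t/3$, which is absurd.

Thus the convex set $\{u-\pi\le t\}$ contains $x+T_x/(3n)$ as well as the disc. It therefore contains an ellipsoid whose increasing semiaxes satisfy $a_i\ge c\sqrt{t/\mu_i}$ for all $i$, and $a_i\ge c$ for $i\ge k$.

Let $Q$ be the nonnegative quadratic that vanishes at its centre and equals $2t$ on its boundary. Then $u-\pi-Q$ has an interior maximum. Hence
$$c\le F(D^2Q)^q\le C\prod_{i=l+1}^k\frac t{a_i^2}.$$
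This proves (6.1).

*Counting.* Let $X_p=\{y\in\overline B_1:p\in\partial_tv(y)\}$. Let $x\in\Sigma_N$ and $p\in p_x+\frac12E_x$. For $y\in X_p$ and $e\in\frac12E_x$,
$$(p+e)\cdot(y-x)-t\le v(y)-v(x)\le p\cdot(y-x)+t.$$
So $X_p\subset x+4T_x$.

Put $\mu=\mu_{l+1}$. The set $x+4T_x$ is covered by $C\prod_{i>l}(\mu/\mu_i)^{1/2}$ balls of radius $r=\sqrt{t/\mu}$. By (6.1), $\prod_{i>l}\mu_i\ge c/t$ and $t\mu^{q-1}\ge c$. Therefore
$$\frac{\nu(X_p)}{|E_x|}\le Cr^{s+\epsilon-n}\mu^{-l}\prod_{i>l}\mu_i^{-1}\le Cr^\epsilon\,(t\mu^{q-1})^{-(l-1)/q}\le Ct^{\epsilon/2}.$$
By Tonelli's theorem,
$$ct^{-\epsilon/2}\le\int\!\!\int_{\partial_tv(x)}\frac{dp}{\nu(X_p)}\,d\nu(x)=|\{p:\nu(X_p)>0\}|\le C .$$
Letting $t\to0$ gives a contradiction. ∎

## 7. The lower bound and the Sobolev criterion

Put $d=n-k+1$. Let $\mathcal H^d_\infty(E)=\inf\sum(\operatorname{diam}E_i)^d$, the infimum being over countable covers of $E$.

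**Lemma 7.1.** *Let $t>0$. Let $\phi\ge0$ be a uniform limit on $\overline B_R(x_0)$ of $C^{1,1}$ functions $\phi_j$ with $D^2\phi_j-tR^{-2}I\notin\Gamma_k$ almost everywhere. If $\phi(x_0)\le Kt$, then*
$$\mathcal H^d_\infty(\{\phi\le\phi(x_0)+t\})\ge c(n,K)R^d .$$

*Proof.* Scale so that $x_0=0$ and $R=t=1$. Fix $j$ with $|\phi_j-\phi|\le\frac18$, and put $b=8(K+1)$.

Let $E$ be the compact set of minimum points of $\phi_j+\frac b2|x-y|^2$, for $|y|\le b^{-1/2}$. Comparison with the value at $0$ shows that $E\subset B_1\cap\{\phi\le\phi(0)+1\}$. The map $T=x+D\phi_j/b$ sends $E$ onto $\overline B_{b^{-1/2}}$. By minimality, it is monotone on $E$.

Almost everywhere on $E$ we have $DT\ge0$ and $DT-2I\notin\Gamma_k$. Orthogonal projections of rank $k$ lie in the open cone $\Gamma_k$. So the $k$-th largest eigenvalue of $DT$ is at most $C(n)$. Hence
$$\det DT\le Cr^{1-k}\det(I+rDT)\qquad\text{for every }r>0 .$$

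By monotonicity, $x+rT(x)$ is injective on $E$. For a Borel set $E'\subset E$ of diameter at most $r$, the area formula gives
$$|T(E')|\le Cr^{1-k}\,|(\mathrm{id}+rT)(E')|\le Cr^d.$$
Summing over a cover of $E$ proves the lemma. ∎

**Proof of Theorem 3(d).** Rescale $B_r(x)$ to $B_{11}$, so that $h(0)=0$. Almost everywhere in $B_{1/2}$ we have $D^2h_j\notin\Gamma_k$, because $D^2w_j\in\partial\Gamma_k$. Lemma 7.1 gives
$$\mathcal H^d_\infty(\{h\le t\}\cap\overline B_{1/4})\ge c(n)\qquad\text{for all }t>0.$$
Every open cover of $\Sigma\cap\overline B_{1/4}$ covers one of these compact sets. Hence $\mathcal H^d_\infty(\Sigma\cap\overline B_{1/4})\ge c(n)$. ∎

**Proof of Theorem 4.** Put $\gamma=2-2/q=2-(k-1)/p>1$ and $K=2^{n+2}$. Let $\omega_r=u_r-u\ge0$. Write $[\Delta u]_{x,r}$ for the mean of $\Delta u$ over $B_r(x)$. Green's formula for the subharmonic function $u$ gives

$$\omega_r(x)-\omega_{r/K}(x)\le Cr^2[\Delta u]_{x,r},\qquad\Delta u_r(x)\le C[\Delta u]_{x,r}\le Cr^{-2}\omega_{2r}(x).\tag{7.1}$$

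We show that
$$M(r)=\max_{\overline B_1}(1-|x|)^n\omega_r(x)=o(r^\gamma).$$
Let $x_0$ be a maximum point. Put $R=(1-|x_0|)/2$ and $t=\omega_r(x_0)/2$. Then $\phi=2^{n+1}t-\omega_r\ge0$ on $\overline B_R(x_0)$.

Concavity gives $F(D^2(u_j)_r)\ge F(D^2u_j)-Cr^2$. By superadditivity of $F$, for large $C_0$,
$$D^2\big(u_j-(u_j)_r\big)-C_0r^2I\notin\Gamma_k .$$

If $t<C_0r^2$, then $M(r)\le Cr^2$. Otherwise Lemma 7.1 applies to $\phi$. It provides $N=\lceil c(R/r)^d\rceil$ disjoint balls $B_r(x_i)$ with $x_i\in\overline B_R(x_0)$ and $\omega_r(x_i)\ge t$.

The union of these balls has measure at most $Cr^{k-1}$. So the $L^p$ norm of $\Delta u$ on it is at most $\epsilon(r)$, for a nondecreasing function with $\epsilon(0+)=0$. For some $i$ we then have
$$[\Delta u]_{x_i,r}\le C\epsilon(r)(R^dr^{k-1})^{-1/p}.$$
Apply (7.1) at $x_i$ and multiply by $2(2R)^n$. In both cases we obtain
$$M(r)\le\tfrac K2M(r/K)+C\epsilon(r)r^\gamma+Cr^2 .$$
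Since $u$ is Lipschitz, $M(r)\le Cr$. Iterating the last inequality therefore gives $M(r)=o(r^\gamma)$.

So, uniformly on $\overline B_{1/2}$, we have $\omega_r=o(r^\gamma)$ and, by (7.1), $\Delta u_r=o(r^{-2/q})$.

We finish with a mollification barrier, as in [Ly, JLZ]. For $A=D^2u_r$ we have $F(A)\ge c$, so $\rho_k(A)\ge c(\Delta u_r)^{1-q}$. The polynomial $\sigma_k(A-sI)$ has $k$ positive roots, whose reciprocals sum to $d/\rho_k$. Hence $A-(\rho_k/n)I\in\overline\Gamma_k$.

It follows that $v=u_r+r^\gamma(\frac18-|x|^2)$ is $k$-convex in $B_{1/2}$ for small $r$. Also $v<u$ on $\partial B_{1/2}$ and $v(0)>u(0)$. By Theorem 2(a), $0\notin\Sigma$. ∎

## 8. Sharpness

Let $q\ge3$. It suffices to work in $\mathbb R^k$, since adding variables on which $u$ does not depend preserves (1.1). Write $x=(x',x_k)$.

### Theorems 3(d) and 4

We use the Pogorelov-type example of [Ur, Lu]:
$$u=r^\alpha(1+x_k^2),\qquad r=|x'|,\quad\alpha=2-2/q.$$
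Its Hessian has the eigenvalue $\alpha(1+x_k^2)r^{-2/q}$ with multiplicity $k-2$. The remaining $2\times2$ block has trace $\alpha(\alpha-1)(1+x_k^2)r^{\alpha-2}+2r^\alpha$ and determinant
$$\big(2\alpha(\alpha-1)(1+x_k^2)-4\alpha^2x_k^2\big)r^{2\alpha-2}.$$
So $u$ is convex near $0$. Moreover,
$$\frac{\sigma_l}{\sigma_k}(D^2u)=\sigma_q\big((D^2u)^{-1}\big)=a(x_k)+b(x_k)r^2,$$
with $a,b$ analytic and $a>0$.

On $\{x'=0\}$ there are no upper test functions, and no lower test functions with Hessian in $\Gamma_k$. Thus $u$ solves (1.1) with a smooth positive $f$. Its singular set has codimension $k-1$, and $u\in W^{2,p}$ for every $p<(k-1)q/2$.

### A construction

The following is in the spirit of [M1, M2]. For $i<k$, let $0\le\phi_i\in W^{2,1}(-1,1)$ and $0<\mu_i\in L^1(-1,1)$ satisfy
$$|\phi_i''|+\phi_i'^2/\phi_i\le C\mu_i\quad\text{almost everywhere.}$$
Define $\Phi_i$ by $\Phi_i''=(1+5C)\mu_i$ and $\Phi_i(0)=\Phi_i'(0)=0$. Put
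$$\underline u=\sum_{i<k}\big(\Phi_i(x_i)+\phi_i(x_i)x_k^2\big),\qquad\overline u=\sum_{i<k}\big(\Phi_i(x_i)+\phi_i(x_i)\big).$$
Checking each $2\times2$ block gives
$$D^2\underline u\ge\operatorname{diag}\Big(\mu_1,\dots,\mu_{k-1},\sum\phi_i\Big)=:\mathcal D.$$

Suppose $F(\mathcal D)\ge c_0>0$ almost everywhere. Let $u$ be the convex solution of $F(D^2u)=c_0$ in $B_1$ with boundary values $\underline u$. By comparison, and by convexity in $x_k$,

$$\underline u\le u\le\overline u.\tag{8.1}$$

On $\{\sum\phi_i=0\}$, the solution is therefore independent of $x_k$. So this set lies in $\Sigma$. A constant multiple of $u$ solves (1.1) with $f=1$.

For a compact null set $E\subset[0,\frac14]$ containing $0$, let $\varrho$ be a regularized distance to $E$. Thus $c\operatorname{dist}(\cdot,E)\le\varrho\le\operatorname{dist}(\cdot,E)$, and $|\varrho'|+\varrho|\varrho''|\le C$ off $E$.

### Theorem 3(a)–(c)

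Let $E$ be a self-similar Cantor set of dimension less than $1-2/q$. Take $\phi_i=\varrho^{2-2/q}$ and $\mu_i=\varrho^{-2/q}\in L^1$. With $t=\max_i\varrho(x_i)$,
$$F(\mathcal D)\ge F(t^{-2/q},\dots,t^{-2/q},t^{2-2/q})\ge c.$$
So $\Sigma$ contains $(E^{k-1}\times\mathbb R)\cap B_1$. As $\dim E\uparrow1-2/q$, its codimension tends to $2(k-1)/q$.

This shows that 3(c) is optimal, and that 3(b) is optimal for $l=1$. For $l=0$, optimality of 3(a) follows from Mooney's three-dimensional examples [M1, M2], after adding $\frac12(x_4^2+\dots+x_k^2)$.

### Proof of Theorem 1(c)

Adding the same quadratic reduces the claim to $n=k=3$, $l=0$. Given $\beta>2$, choose $a>1$ and $b>2a$ with $a+b-1<\beta$. Put $\mathsf L(t)=\log(e/t)$ and
$$E=\{0\}\cup\{(\log j)^{-b}:j\ge j_0\}.$$
The $j$-th gap of $E$ has length comparable to $j^{-1}(\log j)^{-b-1}$. So the $t$-neighbourhood $E_t$ satisfies $|E_t|\approx\mathsf L(t)^{-b}$. Take
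$$\phi_1=|x_1|\,\mathsf L(|x_1|)^{-a},\quad\mu_1=|x_1|^{-1}\mathsf L(|x_1|)^{-a},\quad\phi_2=\varrho^2,\quad\mu_2=\mathsf L(\varrho)^{2a}.$$
The differential inequalities of the construction hold. The $\mu_i$ are integrable because $a>1$ and $b>2a$.

If $|x_1|\ge\varrho(x_2)^3$, then $\mu_1\mu_2\phi_1\ge3^{-2a}$. Otherwise,
$$\mu_1\mu_2\phi_2\ge|x_1|^{-1/3}\mathsf L(|x_1|)^{-a}\ge c.$$
So $\det\mathcal D\ge c$, and the construction gives a solution $u$. By Theorem 1(a), $u\in W^{2,1}_{\rm loc}$.

Let $t$ be small, $x_2\in E_t$ and $|x_3|<\frac12$. By (8.1),
$$u(t,x_2,x_3)+u(-t,x_2,x_3)-2u(0,x_2,x_3)\ge2\Phi_1(t)-2t^2\ge ct\,\mathsf L(t)^{1-a}.$$
Hence the mean of $u_{11}$ over $Q_t=(-t,t)\times E_t\times(-\frac12,\frac12)\subset B_{3/4}$ is at least $c\,\mathsf L(t)^{1-a}/t$. Jensen's inequality gives
$$\int_{Q_t}u_{11}\log^\beta(2+u_{11})\ge c\,\mathsf L(t)^{\beta+1-a-b}\to\infty\qquad\text{as }t\to0.\qquad∎$$
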